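\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\def\C{{\mathbf C}}
\def\R{{\mathbf R}}
\def\Z{{\mathbf Z}}
\def\Q{{\mathbf Q}}
\def\A{{\mathbf A}}
\def\g{{\mathfrak g}}
\def\h{{\mathfrak h}}
\def\k{{\mathfrak k}}
\def\p{{\mathfrak p}}
\def\m{{\mathfrak m}}
\def\n{{\mathfrak n}}
\def\q{{\mathfrak q}}
\def\fa{{\mathfrak a}}
\def\fc{{\mathfrak c}}
\def\fl{{\mathfrak l}}
\def\fs{{\mathfrak s}}
\def\fu{{\mathfrak u}}
\def\W{{\mathcal W}}
\def\V{{\mathcal V}}
\def\T{{\mathcal T}}
\def\Y{{\mathcal Y}}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
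\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{The Fourier expansion of modular forms along even parabolic subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Let $P=MN$ be the Jacobson--Morozov parabolic of an even nilpotent element in a real semisimple group $G$. Let $\pi$ be cohomologically induced, for instance in the good range, from a finite-dimensional representation of a $\theta$-stable parabolic subalgebra of the same type. For every generic character of $N$ we determine the generalized Whittaker functions of $\pi$ of moderate growth: they are integrals of an exponential over a middle-dimensional contour in a flag variety of $K$. We deduce the Fourier expansion of cusp forms along $N/[N,N]$. When the flag variety is the twistor line, the integral is Pollack's $K$-Bessel formula for quaternionic modular forms. We also give the contour in closed form for the discrete series attached to two-step $N$.
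\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction} This paper extends the explicit Fourier expansion of quaternionic modular forms \cite{Pol} to every semisimple group and every parabolic subgroup that comes from an even nilpotent orbit.

\subsection{Modular forms and generalized Whittaker functions} A Siegel modular form has numerical Fourier coefficients because a character of the Siegel unipotent radical carries only one Whittaker function, an exponential. Building on work of Gross--Wallach \cite{GW}, Wallach \cite{Wal} and Gan--Gross--Savin \cite{GGS}, Pollack found the function that replaces this exponential on the quaternionic groups. Take the representation with minimal $K$-type $Sym^{2n}(\C^2)\boxtimes \mathbf 1$ and a nontrivial character $\chi$ of the Heisenberg unipotent radical. By \cite[Theorem 1.2.1]{Pol}, a generalized Whittaker function of moderate growth is, on the Levi subgroup, a multiple of the vector with components
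\begin{equation}\label{eq:Pol} \nu(m)^n|\nu(m)|\,(|p|/p)^{j}\,K_j(|p|),\qquad -n\le j\le n.\end{equation}
Here $\nu$ is the similitude, and $p=p(m)$ is a cubic polynomial attached to $\chi$ times a factor of automorphy. The multiple is zero if $p$ vanishes somewhere. For generic $\chi$, the dimension of the Whittaker space of the quaternionic discrete series had been found earlier in \cite{Wal}.

Formulas like \eqref{eq:Pol} have since been obtained for $\mathrm{SO}(3,n)$ \cite{Pol3} and $\mathrm{U}(2,n)$ \cite{HMY}, and Narita \cite{Nar} has studied the non-abelian terms of the quaternionic expansion. For minimal parabolics there are formulas for discrete series of groups of small rank, for example in \cite{Oda,Tan}. These works solve the differential equations in coordinates adapted to one family of groups.

We start instead from the fact, known to Neitzke, Pioline and Vandoren \cite{NPV}, that Bessel functions arise as Penrose transforms of exponentials, that is, as contour integrals on the twistor line. In general the twistor line becomes a flag variety of $K$. The difficulty is to find a contour there that gives moderate growth, and to show that there are no other solutions. Related ideas are Gindikin's Fourier analysis of $\overline\partial$-cohomology in non-convex tubes \cite{Gin}, the sheaf-theoretic description of representations by Kashiwara and Schmid \cite{KS}, and Givental's integrals for spherical Whittaker functions \cite{Giv}.

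\subsection{The main results} Let $G$ be the group of real points of a simply connected semisimple group $G_\C$, and $\g$ its Lie algebra. Fix the neutral element $h\ne0$ of an $\mathfrak{sl}_2$-triple in $\g$, and assume that $\ad h$ has even eigenvalues. Write $\g_j$ for its $2j$-eigenspace. Let $P=MN$ be the parabolic with $\m=\g_0$ and $\n=\bigoplus_{j>0}\g_j$, and $P^-=MN^-$ its opposite. Choose a Cartan involution $\theta$ with $\theta h=-h$. It gives $\g=\k\oplus\p$ and a maximal compact subgroup $K$. Scale the Killing form $B$ so that $B(h,h)=2$. The unitary characters of $N$ are
\[\chi_\omega(n)=e^{iB(\omega,\log n)},\qquad \omega\in\g_{-1}.\]
Call $\omega$ \emph{generic} if it lies in the open $M_\C$-orbit. Equivalently, there is an $e_\omega\in\g_1$, necessarily unique, with $[e_\omega,\omega]=h$.

Set $X=G_\C/P^-_\C$, with base point $x_0$. Each point of the big cell $X^\circ=N_\C x_0$ is $x=n(x)x_0$ for a unique $n(x)\in N_\C$. Let $z_0\in X$ have $\theta$-stable isotropy algebra $\q=\fl_\C\oplus\fu$. Then $D=Gz_0\simeq G/L$ is open in $X$, and $Z=Kz_0\simeq K/K_L$, with $K_L=K\cap L$, is a compact complex submanifold. Put $s=\dim_\C Z$, $D^\circ=D\cap X^\circ$ and $Z^\circ=Z\cap X^\circ$. Define $Y(x)\in\n$ by $n(x)\in N\exp(iY(x))$, and set
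\[\Omega=\{Y\in\n:\exp(iY)x_0\in D\}.\]
We call a generic $\omega$ \emph{positive} if $e_\omega\in\Omega$.

A \emph{weight} is an irreducible algebraic representation $V$ of $M_\C$. It defines a homogeneous bundle $\V$ on $X$ with fiber $V$ at $x_0$; we write $V_0$ for the fiber at $z_0$. With $\Pi_j$ the derived Bernstein functors of \cite{KV}, put
\[\pi^j=\Pi_j\big(U(\g_\C)\otimes_{U(\q)}V_0^\vee\big),\qquad \pi=\pi^s.\]
We assume throughout that
\begin{equation}\label{eq:van}\pi^j=0\quad\text{for }j<s.\end{equation}
This holds in the weakly good range \cite[Theorem 0.50]{KV}. In particular it holds if $\V^\vee\otimes\kappa_X$ is globally generated, where $\kappa$ denotes the canonical bundle. In that case $\pi$ is irreducible. It is then a Vogan--Zuckerman module if $\dim V=1$, and a discrete series representation if $L$ is compact. Its minimal $K$-type is the bottom layer
\[\tau=H^0(Z,\V^\vee\otimes\kappa_Z),\]
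the space of holomorphic $\V^\vee$-valued $s$-forms on $Z$. The bottom layer maps to $\pi$ for every weight.

Denote by $\Wh_\omega(\pi)$ the space of $(\g,K)$-maps $v\mapsto\W_v$ from $\pi$ to the smooth functions of moderate growth on $G$ that satisfy $\W_v(ng)=\chi_\omega(n)\W_v(g)$. Since $G=NMK$, it is enough to know these functions on $M$.

\begin{theorem}\label{thm:main} Suppose that $\omega$ is generic.
\begin{enumerate}
\item If $\omega$ is not positive, then $\Wh_\omega(\pi)=0$.
\item If $\omega$ is positive, there is a semialgebraic cycle $C$ of codimension $s$ in $\Omega$, independent of $V$, and an isomorphism $u\mapsto\W^{\omega,u}$ of $V$ onto $\Wh_\omega(\pi)$, such that
\begin{equation}\label{eq:main}\W^{\omega,u}_v(m)=\int_{\Gamma_m}e^{iB(\omega,\,\Ad(m)\log n(z))}\,\big\langle n(z)m^{-1}u,\,v(z)\big\rangle\end{equation}
for all $v\in\tau$ and almost all $m\in M$. Here $\Gamma_m=\{z\in Z^\circ:\Ad(m)Y(z)\in C\}$, and the integral converges absolutely.

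Moreover, there is a neighborhood $\mathcal U$ of $1$ in $M$ such that, for almost every $m_1$, formula \eqref{eq:main} holds for every $m\in\mathcal Um_1$ with the fixed contour $\Gamma_{m_1}$.
\end{enumerate}
\end{theorem}

The cycle is constructed in section \ref{sec:pos} from an explicit polynomial vector field on $\n$. It represents the cone on the unstable cell of that field at $e_\omega$.

Every even nilpotent orbit of a complex group yields discrete series to which part (2) applies. Given a triple $(e,h,f)$, take the real form with $\theta=\exp(\frac\pi2\ad(e-f))$, and take $z_0=\exp(ie)x_0$. Then $L$ is compact and $f$ is positive. If $N$ is abelian this gives the holomorphic discrete series of a tube domain; then $s=0$ and \eqref{eq:main} is the classical exponential. If $N$ is a Heisenberg group, then $s=1$ and we obtain the quaternionic representations.

\subsubsection{The contour in closed form} By the \emph{two-step case} we mean the construction just described, with $\g_j=0$ for $j>2$. The resulting representations are Borel--de Siebenthal discrete series and their continuations \cite{OW}. Besides the groups of \cite{Pol}, this case includes $\mathrm{Spin}(2p,q)$ and $\mathrm{SU}(2p,q)$ for $q\ge p$, the rank one form of $F_4$, and split $E_7$ and $E_8$.

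Put $K_M=K\cap M$ and $M^+=\exp(\m\cap\p)$, so that $G=NM^+K$. We will see that $\Ad(K_M)e\subseteq\g_1$ is a compact symmetric space of dimension $s$, and that $y\mapsto\exp(iy)x_0$ identifies its complexification with $Z^\circ$. Let $\Gamma_0\subseteq\g_{1,\C}$ be the noncompact dual symmetric space through $e$, defined in \eqref{eq:Gamma0}.

\begin{theorem}\label{thm:two} In the two-step case, \eqref{eq:van} holds whenever $\tau\neq0$, and the positive elements form the orbit $\Ad(M)f$. For $\omega$ positive and $m\in M^+$, the function $y\mapsto B(\omega,\Ad(m)y)$ attains its maximum on $\Ad(K_M)e$ at a single point $\Ad(k_m)e$. Up to one nonzero constant,
\[\W_v^{\omega,u}(m)=\int_{y\in\Ad(k_m)\Gamma_0}e^{-B(\omega,\Ad(m)y)}\,\big\langle\exp(iy)m^{-1}u,\,v\big\rangle,\]
with the contour oriented continuously in $m$. On this contour $B(\omega,\Ad(m)y)$ is real, positive and proper.
\end{theorem}

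In subsection \ref{subsec:ex} we recover \eqref{eq:Pol}, also for non-generic characters, and we write out the formula on split $E_7$ and $E_8$. On $E_7$ it reduces to an integral in one variable.

\subsubsection{The Fourier expansion} Suppose that $G$ and $h$ are defined over $\Q$. As in \cite{GGS}, call a $(\g,K)$-map $v\mapsto\varphi_v$ from $\pi$ to the automorphic forms on $G(\A)$ a \emph{modular form of weight $V$}. Let $\varphi^0_v$ be the constant term of $\varphi_v$ along $[N,N]$.

\begin{corollary}\label{cor:FE} If $\varphi$ is cuspidal, there are unique vectors $a_\varphi(\omega)\in V$ such that
\[\varphi_v^0(g)=\sum_{\omega\in2\pi\g_{-1}(\Q),\ \omega\ \mathrm{positive}}\W_v^{\omega,\,a_\varphi(\omega)}(g)\]
for all $v\in\pi$ and $g\in G(\R)$. In particular, the Fourier coefficients are numbers when $\dim V=1$.
\end{corollary}

These results have three limitations. Non-generic characters, which matter only for non-cuspidal forms, are treated only under the hypothesis of Theorem \ref{thm:top}. Outside the two-step case the contour is defined by a flow, not in closed form. Finally, not every discrete series representation is attached to an even parabolic.

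\subsection{Outline of paper} Section \ref{sec:geom} contains the geometry of $\Omega$. In section \ref{sec:DE} we rewrite the Whittaker equations as a $\overline\partial$-problem on $D^\circ$, and in section \ref{sec:sol} we solve it in terms of a relative cohomology group of $\Omega$. Section \ref{sec:pos} computes this group by Morse theory. Theorem \ref{thm:main} is proved in section \ref{sec:final}, Theorem \ref{thm:two} in section \ref{sec:two}, and Corollary \ref{cor:FE} in section \ref{sec:cusp}.

\section{Even gradings and associated flag domains}\label{sec:geom} In this section we collect the geometric facts used later. A bar denotes conjugation with respect to $G$, and $\q_x$ is the isotropy algebra of $x\in X$. We abbreviate $\Ad(g)A$ to $gA$. The form $(A,A')=-B(A,\theta A')$ is an inner product on $\g$, which we extend bilinearly. Since $X^\circ$ is dense and $P$-stable, and $G=PK$, we may and do take $z_0\in Z^\circ$. Its stabilizer in $G_\C$ is denoted $Q$.

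Given $\omega\in\g_{-1}$, put
\[\ell(Y)=B(\omega,Y),\qquad\Omega_-=\{Y\in\Omega:\ell(Y)<0\}.\]
We identify functions on $\n$ with $N$-invariant functions on $X^\circ$. Thus $\ell(x)=\im B(\omega,\log n(x))$ is pluriharmonic. The \emph{dilations} are the elements $d_t=\exp(\frac12\log(t)h)$ for $t>0$; they act on $\g_j$ by $t^j$.

\subsection{Generic characters}
\begin{definition} The element $\omega$ is \emph{nondegenerate on $D$} if $B(\omega,\n_\C\cap\q_x)\ne0$ for every $x\in D\setminus D^\circ$.\end{definition}

\begin{lemma}\label{lem:generic} A generic $\omega$ is nondegenerate on $D$, and $N_\C$ acts freely on $\omega+\m_\C+\n_\C$.\end{lemma}
\begin{proof} By $\mathfrak{sl}_2$-theory, $\ad\omega$ is injective on $\n$, and the centralizer of $\omega$ in $G_\C$ lies in $P^-_\C$ and has dimension $\dim M$. If $Y\ne0$ has lowest graded component $Y_j$, then $\exp Y$ changes the degree $j-1$ component of any element of $\omega+\m_\C+\n_\C$ by $[Y_j,\omega]\neq0$. So the action is free.

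Suppose that $B(\omega,\n_\C\cap\q_x)=0$; we show that $x\in X^\circ$. The condition is $N_\C$-invariant, so by the Bruhat decomposition we may assume $h\in\q_x$. Then $\q_x$ is graded, hence orthogonal to $\omega$, and $\omega$ lies in its nilradical. Write $x=gx_0$. Both $\omega$ and $g^{-1}\omega$ lie in $\n^-_\C$ and have centralizers of dimension $\dim M$, so both lie in the open $P_\C^-$-orbit there. We may therefore take $g$ to centralize $\omega$, and then $x=x_0$.
\end{proof}

\subsection{A norm function on $\Omega$} Choose $c>0$ so that $-cB(h,\cdot)$ is the differential of a character $\lambda$ of $P_\C^-$. Let $\mathbf v$ be a lowest weight vector, of weight $\lambda$, in an irreducible representation of $G_\C$. Because $h$ is conjugate to $-h$, this representation has a nondegenerate invariant bilinear form. One has $\langle g\mathbf v,g'\mathbf v\rangle\ne0$ exactly when $gx_0$ and $g'x_0$ are opposite. Define
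\[\delta(x)=\big|\langle n(x)\mathbf v,\overline{n(x)}\mathbf v\rangle\big|^{1/2c},\qquad x\in X^\circ.\]
For $g\in G$ with $gx\in X^\circ$, invariance of the form gives
\begin{equation}\label{eq:cocycle}\delta(gx)=|\lambda(p)|^{-1/c}\,\delta(x),\qquad\text{where }g\,n(x)=n(gx)\,p.\end{equation}
So $\delta$ is $N$-invariant, transforms under $M$ by a positive character, and satisfies $\delta(d_tY)=t\delta(Y)$. For a function $F$ on $X^\circ$ and $A\in\g$, write $AF(x)=\frac d{dt}F(\exp(tA)x)|_{t=0}$.

\begin{lemma}\label{lem:delta} The function $\delta$ has the following properties.
\begin{enumerate}
\item $\Omega$ is a union of connected components of $\{\delta>0\}$, and $\delta$ is proper on $Z^\circ$.
\item At $x=nx_0$, one has $A\ell=\im B(n\omega,A)$ and, if $\delta(x)>0$, $A\log\delta=\re B(nh,A)$.
\item On $D^\circ$, the Levi form of $-\log\delta$ is nondegenerate and has exactly $s$ negative eigenvalues.
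\end{enumerate}\end{lemma}
\begin{proof} (1) A $\theta$-stable parabolic is opposite to its conjugate, so $\delta>0$ on $D^\circ$. Conversely, if $x$ is opposite to $\bar x$, then its $G$-orbit is open. Thus $D^\circ$ is open and closed in $\{\delta>0\}$. By compactness of $Z$, the function $\delta(z)^{2c}$ on $Z^\circ$ is at least a constant times $\|n(z)\mathbf v\|\,\|\overline{n(z)}\mathbf v\|$, which is proper.

(2) Write $\exp(tA)n=n\exp(t\,n^{-1}A)$ and split $n^{-1}A$ along $\n_\C\oplus\q_{x_0}$. The first component gives the derivative of $\ell$, and the second gives that of $\log\delta$ by \eqref{eq:cocycle}.

(3) The Levi form is $G$-invariant by \eqref{eq:cocycle}, so we compute it at $z_0$, in the coordinates $\exp(A)z_0$ with $A\in\bar\fu$. Let $h_0$ be the conjugate of $h$ that is central in $\fl_\C$ and positive on $\bar\fu$. Put $\mathbf w=n(z_0)\mathbf v$ and $\mathbf w'=\overline{n(z_0)}\mathbf v$. Up to a pluriharmonic function, $2c\log\delta$ is the logarithm of the modulus of
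\[\langle e^{-\bar A}e^A\mathbf w,\mathbf w'\rangle=\langle\mathbf w,\mathbf w'\rangle\big(1-cB(h_0,[A,\bar A])+O(|A|^3)\big).\]
So the Levi form of $-\log\delta$ is $\frac12B([h_0,A],\bar A)$. This is positive definite on $\bar\fu\cap\p_\C$ and negative definite on $\bar\fu\cap\k_\C$, and the latter space has dimension $s$.
\end{proof}

\section{The differential equations}\label{sec:DE} In this section we identify $\Wh_\omega(\pi)$ with a Dolbeault cohomology group, first on $D$ and then on $D^\circ$.

\subsection{Tempered distributions} Write $\mathcal S'(U)$ for the tempered generalized functions on a Nash manifold $U$. We use the following facts; see \cite{AG1,AG2}.
\begin{enumerate}
\item[(T1)] Restriction to an open semialgebraic subset is surjective. Elements of $\mathcal S'(U)$ have finite order, so one supported on the zero set of an ideal of Nash functions is killed by a power of that ideal.
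\item[(T2)] Let $J\subseteq\R$ be an open interval with coordinate $t$. On $\mathcal S'(J\times U)$, the operators $\partial_t$ and $\partial_t+1$ are surjective. The kernel of $\partial_t$ is $\mathcal S'(U)$. The kernel of $\partial_t+1$ is $e^{-t}\mathcal S'(U)$ if $J$ is bounded below, and is $0$ otherwise. (For the surjectivity of $\partial_t+1$, extend to $J=\R$ and take Fourier transforms.)
\item[(T3)] The de Rham complex $\T(U)$ of tempered currents computes $H^*(U;\C)$.
\end{enumerate}

\subsection{The Penrose transform} For an open semialgebraic $U\subseteq G$ that is stable under $N\times K_L$, let $E(U)$ be the space of $F\in\mathcal S'(U)$ with $F(ng)=\chi_\omega(n)F(g)$. The algebra $\g_\C$ acts on $E(U)$ by right differentiation. Form the relative Lie algebra complex
\[\mathcal C^j(U)=\Hom_{K_L}\big(\wedge^j(\q/\k_{L,\C}),\,E(U)\otimes V_0\big).\]
When $L$ is compact, $\mathcal C(G)$ is the complex of tempered $(N,\chi_\omega)$-equivariant $\V$-valued currents of type $(0,j)$ on $D$. We view $v\in\tau$ as a $K_L$-equivariant function $K\to\wedge^s(\fu\cap\k_\C)\otimes V_0^\vee$.

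\begin{proposition}\label{prop:penrose} There is an isomorphism $H^s(\mathcal C(G))\simeq\Wh_\omega(\pi)$. If the cocycle $\alpha$ corresponds to $\W$, then
\begin{equation}\label{eq:penrose}\W_v(g)=\int_K\langle\alpha(gk),v(k)\rangle\,dk\qquad(v\in\tau).\end{equation}
\end{proposition}
\begin{proof} Put $E=E(G)$. A $K$-finite, $Z(\g_\C)$-finite distribution is an analytic function, and is fixed by convolution with some test function \cite[Theorem 1]{HC}. It is therefore tempered if and only if it has moderate growth. So $\Wh_\omega(\pi)=\Hom_{\g,K}(\pi,E)$.

Applying the Bernstein functor to the Koszul resolution shows that the $\pi^j$ are the homology modules of a complex of projective $(\g,K)$-modules
\[P_j=U(\g_\C)\otimes_{U(\k_\C)}\mathrm{Ind}_{K_L}^K\big(\wedge^j(\q/\k_{L,\C})\otimes V_0^\vee\big).\]
In this complex, $v\in\tau$ is the cycle $1\otimes v$. By \eqref{eq:van} the complex is split exact in degrees below $s$. Evaluation on cycles thus identifies $H^s(\Hom_{\g,K}(P_\bullet,E))$ with $\Hom_{\g,K}(\pi,E)$. By Frobenius reciprocity, $\Hom_{\g,K}(P_\bullet,E)$ is the complex $\mathcal C(G)$ with $E$ replaced by the product $\widehat E$ of its $K$-isotypic components. Evaluation on $1\otimes v$ is \eqref{eq:penrose}.

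It remains to see that $E$ and $\widehat E$ give the same cohomology. Let $E'$ be the quotient of their spaces of $K_L$-finite vectors. A nonzero polynomial in the Casimir element of $K$ vanishes on only finitely many $K$-types, and on the others it is inverted by convolution with a distribution on $K$. So it is bijective on $E'$. On the other hand, for a finite-dimensional module $F$, the Casselman--Osborne lemma shows that some such polynomial kills $H^*(\q\cap\k_\C,K_L;E'\otimes F)$. These groups therefore vanish. The Hochschild--Serre spectral sequence of $\q\cap\k_\C\subseteq\q$ now gives $H^*(\q,K_L;E'\otimes V_0)=0$.
\end{proof}

\subsection{Restriction to the big cell} Set $G^\circ=\{g\in G:gz_0\in X^\circ\}=G\cap N_\C Q$. The next statement is a cohomological version of the vanishing on small cells familiar from Bruhat theory; compare \cite{Wal88}.

\begin{proposition}\label{prop:clean} If $\omega$ is nondegenerate on $D$, then $\mathcal C(G)\to\mathcal C(G^\circ)$ is a quasi-isomorphism.\end{proposition}
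\begin{proof} Let $\h=\n_\C\oplus\q$ act on functions by left and right differentiation, and put
\[\mathcal K(U)=C^\bullet(\h,K_L;\mathcal S'(U)\otimes\chi_\omega\otimes V_0).\]
We have $U\simeq N\times(N\backslash U)$, and $N$ is an affine space. By (T2), the $\n$-cohomology of $\mathcal S'(U)\otimes\chi_\omega$ is $E(U)$, in degree $0$. Hence $\mathcal C(U)\to\mathcal K(U)$ is a quasi-isomorphism, and we may work with $\mathcal K$.

Choose Zariski open sets $N_\C Q=U_0\subset\dots\subset U_r=G_\C$ such that each difference is a single $(P_\C,Q)$-double coset. Fix $i\ge1$ and put $O=U_i\setminus U_{i-1}$. Let $\mathcal M\subseteq\mathcal S'(G\cap U_i)$ consist of the elements supported on $O$. By (T1), it suffices to prove that
\[\mathcal K'=C^\bullet(\h,K_L;\mathcal M\otimes\chi_\omega\otimes V_0)\]
is acyclic.

The isotropy algebra $\h_g$ of $g\in O$ is isomorphic to $\n_\C\cap\q_{gz_0}$, and it is the Lie algebra of a unipotent group. These algebras form a vector bundle on $O$. By hypothesis, the closed subset $O_{\rm bad}\subseteq O$ on which $d\chi_\omega(\h_g)=0$ does not meet $G$. Take generators $p_j$ of the ideal of $O_{\rm bad}\cup(G_\C\setminus U_i)$, and average $\sum p_j\bar p_j$ over $K_L$. The nonvanishing locus of the result is a $K_L$-stable affine open set $U'\subseteq U_i\setminus O_{\rm bad}$ that contains $G\cap U_i$. Put $O'=O\cap U'$, and let $I\subseteq\C[U']$ be its ideal. Since $U'$ is affine, there is a regular map $b:U'\to\h$ with
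\[b(g)\in\h_g\quad\text{and}\quad d\chi_\omega(b(g))=1\qquad\text{for all }g\in O'.\]
After averaging, $b$ is $K_L$-equivariant. Contraction with $b$ then acts on $\mathcal K'$, and $\mathcal L_b=d\iota_b+\iota_bd$ is homotopic to zero. We show that $\mathcal L_b-1$ is locally nilpotent. Then $\mathcal L_b$ is invertible, and $\mathcal K'$ is acyclic.

By (T1), $\mathcal M$ is the union of the $\h$-stable subspaces $\mathcal M_k$ killed by $I^{k+1}$. The operator $\mathcal L_b$ is a sum of three terms, acting on $\chi_\omega\otimes V_0$, on $\wedge^\bullet\h^\vee$ and on $\mathcal M$. The vector field $\rho(b)$ defined by $b$ vanishes on $O'$. So on the graded pieces the three terms are $\C[O']$-linear and commute. We examine them in turn.

The first term is $1$ plus a nilpotent operator, because the $\q$-component of $b(g)$ is nilpotent.

The second term is the derivation dual to $a\mapsto[b,a]$, where the bracket is that of the action Lie algebroid $\C[O']\otimes\h$. On $O'$ we have $\rho([b,a])=[\rho(b),\rho(a)]=0$. So this map takes values in the sections of the isotropy bundle. On those sections it is the pointwise operator $\ad b(g)$, which is nilpotent.

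The third term is $\rho(b)$. On the fiber of $I/I^2$ at $g$ it acts through the isotropy action of $b(g)$, which is nilpotent. Write $\rho(b)=\sum y_j\partial_j$ with $y_j\in I$ and vector fields $\partial_j$. Then $\rho(b)$ acts on $\mathcal M_0$ as multiplication by $-\sum\partial_j(y_j)$. This is minus its trace on $I/I^2$, hence zero. Finally, $\mathcal M_k/\mathcal M_{k-1}$ embeds equivariantly in $\Hom_{\C[O']}(I^k/I^{k+1},\mathcal M_0)$, so $\rho(b)$ is nilpotent on it.
\end{proof}

\section{Solution to the equations}\label{sec:sol} We now compute the cohomology of $\mathcal C(G^\circ)$.

\subsection{First steps} Put
\[\widetilde\Omega=N\backslash G^\circ/K_L\simeq M^+\times Z^\circ.\]
The map $(m,z)\mapsto mY(z)$ makes $\widetilde\Omega$ a bundle over $\Omega$ with contractible fiber $L/K_L$. We pull $\ell$ and $\delta$ back to $\widetilde\Omega$.

Extend $\chi_\omega$ holomorphically to $N_\C$. For $u\in V$, define a holomorphic section of $\V$ on $X^\circ$ by
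\[\phi_u(x)=\chi_\omega(n(x))\,n(x)u.\]
As a function $G^\circ\to V_0$, it is $\q$-invariant and $(N,\chi_\omega)$-equivariant.

For $g\in G^\circ$ we have $\g_\C=g^{-1}\n_\C\oplus\q$. So $\q/\k_{L,\C}$ is identified with the complexified tangent space of $\widetilde\Omega$. The $N$-invariant scalar cochains are thus the currents on $\widetilde\Omega$, with the de Rham differential. If $u_a$ is a basis of $V$, every element of $\mathcal C(G^\circ)$ is uniquely $\sum\phi_{u_a}\eta_a$ with currents $\eta_a$, and its differential is $\sum\phi_{u_a}d\eta_a$.

The matrix of the $\phi_{u_a}$ is the product of $e^{-\ell}$, an invertible Nash matrix, and a factor $e^{i\psi}$ with $\psi$ real and Nash. Hence the cochain is tempered exactly when each $e^{-\ell}\eta_a$ is. This proves
\begin{equation}\label{eq:dR}\mathcal C(G^\circ)\simeq e^{\ell}\T(\widetilde\Omega)\otimes V.\end{equation}

\subsection{The topological formula}
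\begin{theorem}\label{thm:top} If $\omega$ is nondegenerate on $D$, then
\[\Wh_\omega(\pi)\simeq H^s(\Omega,\Omega_-;\C)\otimes V.\]
If $\eta$ is a closed tempered current of degree $s$ on $\widetilde\Omega$ supported in $\{\ell\ge0\}$, then $[\eta]\otimes u$ corresponds to the class of $\phi_u\eta$ in $H^s(\mathcal C(G^\circ))$.
\end{theorem}
\begin{proof} By Propositions \ref{prop:penrose} and \ref{prop:clean} and by \eqref{eq:dR}, we must compute the cohomology of $e^\ell\T(\widetilde\Omega)$. Put $U_\pm=\{\pm\ell>1\}\subseteq\widetilde\Omega$. The dilations identify each of these with the product of a Nash manifold and a half-line with coordinate $\ell$. By (T2), the complex $e^\ell\T(U_-)$ is acyclic, and the inclusion $\T(U_+)\subseteq e^\ell\T(U_+)$ is a quasi-isomorphism.

Let $\T'$ be the complex of tempered currents supported in $\{\ell\ge-1\}$. The first statement and (T1) show that $e^\ell\T'\subseteq e^\ell\T(\widetilde\Omega)$ is a quasi-isomorphism. The restrictions $\T'\to\T(U_+)$ and $e^\ell\T'\to e^\ell\T(U_+)$ are surjective. They have the same kernel, namely the tempered currents supported in $\{|\ell|\le1\}$. So $\T'\subseteq e^\ell\T'$ is a quasi-isomorphism as well.

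Finally, $\T'$ is the kernel of the surjection $\T(\widetilde\Omega)\to\T(U_-)$. By (T3) its cohomology is $H^*(\widetilde\Omega,U_-;\C)$. This equals $H^*(\Omega,\Omega_-;\C)$, because $U_-\subseteq\{\ell<0\}$ is a homotopy equivalence and $L/K_L$ is contractible.
\end{proof}

\section{Positivity}\label{sec:pos} In this section $\omega$ is generic, and we compute $H^*(\Omega,\Omega_-)$ by Morse theory for the function $F=\ell/\delta$. Perturbing by a defining function of the boundary in this way is in the spirit of the open embedding theorem of Schmid and Vilonen \cite{SV}. Note that $\ell(e_\omega)=\frac12B(h,h)=1$.

\subsection{A vector field} For $Y\in\n$ define
\[\mu(Y)=\im\Ad(e^{iY})\big(\omega-i\ell(Y)h\big)\in\g,\qquad
\xi(Y)=\frac d{dt}\,Y\big(\exp(-t\,\theta\mu(Y))\,e^{iY}x_0\big)\Big|_{t=0}.\]
Then $\xi$ is a polynomial vector field on $\n$. By Lemma \ref{lem:delta}(2), $AF=\delta^{-1}B(\mu,A)$ at $e^{iY}x_0$. Therefore
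\begin{equation}\label{eq:xi}\xi F=\delta^{-1}|\mu|^2\ \text{ on }\Omega,\qquad\xi\ell=|\mu|^2\ \text{ on }\{\ell=0\}.\end{equation}

\begin{lemma}\label{lem:mu} One has $\mu(Y)=0$ if and only if $Y\in\R e_\omega$.\end{lemma}
\begin{proof} With $t=\ell(Y)$, the equation $\mu(Y)=0$ says that $e^{2iY}$ takes $\omega-ith$ to $\omega+ith$. A computation in $\mathfrak{sl}_2$ shows that $\exp(2ite_\omega)$ does so. By Lemma \ref{lem:generic}, no other element of $N_\C$ does.\end{proof}

Let $\Sigma$ be the unit sphere of $\n$, and put $\Sigma_D=\Sigma\cap\Omega$. Every $Y\ne0$ is uniquely $d_{r(Y)}Y'$ with $Y'\in\Sigma$, and $0\notin\Omega$. Project $\xi$ along the dilations to a smooth vector field on the compact manifold $\Sigma$, again called $\xi$. The identities \eqref{eq:xi} are unaffected. By Lemma \ref{lem:delta}(2), $\xi\log\delta$ is bounded on $\Sigma\cap\{\delta>0\}$, so the flow preserves $\Sigma_D$.

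On $\Sigma_D$ the infinitesimal action $R:\g\to T_Y\Sigma$ is surjective, and $\xi=\delta RR^*dF$. So $\xi$ is the gradient of $F$ there, for a suitable Riemannian metric.

\begin{lemma}\label{lem:index} If $\omega$ is not positive, $F$ has no critical point in $\Sigma_D\cap\{\ell\geq0\}$. If $\omega$ is positive, the only one is $e_\omega/|e_\omega|$, and it is nondegenerate of index $s$.\end{lemma}
\begin{proof} By Lemma \ref{lem:mu}, only the statement about the Hessian needs proof. Put $\Phi=\ell-\log\delta$. For $\ell(Y)=1$ we have $\Phi(d_tY)=t-\log t+\log F(Y)$. So $e_\omega$ is a critical point of $\Phi$ on $\Omega$, with the same index and nullity as the critical point of $F$.

Now view $\Phi$ on $D^\circ$. The $N$-orbit of $\exp(ie_\omega)x_0$ consists of critical points, and it is totally real of maximal dimension. Hence the Levi form of $\Phi$ at this point is a positive multiple of the Hermitian extension of its Hessian on $\Omega$. As $\ell$ is pluriharmonic, Lemma \ref{lem:delta}(3) finishes the proof.
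\end{proof}

\subsection{The unstable cell} If $\omega$ is positive, let $C_1\subseteq\Sigma_D$ be the unstable manifold of $\xi$ at $e_\omega/|e_\omega|$. It is an embedded open cell of codimension $s$. If $\omega$ is not positive, let $C_1$ be empty.

\begin{proposition}\label{prop:cell} The set $C_1$ is closed in $\Sigma_D$, and $\ell\ge\epsilon$ on $C_1$ for some $\epsilon>0$. If $\omega$ is not positive, $H^*(\Omega,\Omega_-;\Z)=0$. If $\omega$ is positive, $H^s(\Omega,\Omega_-;\Z)$ is infinite cyclic, generated by the class of the cone $\bigcup_td_tC_1$.\end{proposition}
\begin{proof} By \eqref{eq:xi}, Lemma \ref{lem:mu} and compactness, there is an $\epsilon>0$ with $\xi\ell>0$ on $\Sigma\cap\{|\ell|\le\epsilon\}$. So a backward trajectory in $\Sigma_D$ that meets $\{\ell\le\epsilon\}$ enters $\Sigma_-=\Sigma\cap\Omega_-$ and stays there.

On any other backward trajectory, $\ell>\epsilon$ and $F$ is bounded above. Thus $\delta$ is bounded away from $0$, and the trajectory remains in a compact subset of $\Sigma_D$. It must converge to a critical point with $\ell>0$, so it lies in $C_1$.

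It follows that $\ell\ge\epsilon$ on $C_1$, and that $\Sigma_D\setminus C_1$ is the increasing union of the forward translates of $\Sigma_-$. So $\Sigma_D\setminus C_1$ is open, and the inclusion of $\Sigma_-$ in it is a homotopy equivalence. The Thom isomorphism gives $H^j(\Sigma_D,\Sigma_-)\simeq H^{j-s}(C_1)$. Since $(\Omega,\Omega_-)\simeq\R_{>0}\times(\Sigma_D,\Sigma_-)$, we are done.
\end{proof}

We can now define the cycle of Theorem \ref{thm:main}. The oriented cell $C_1$ has a class in the Borel--Moore homology of the semialgebraic set $\Sigma_D\cap\{\ell\ge\epsilon\}$. By semialgebraic triangulation \cite[Chapter 9]{BCR}, this class contains a semialgebraic cycle. Let $C$ be the cone on any such cycle. It generates $H^s(\Omega,\Omega_-;\Z)$, and
\begin{equation}\label{eq:cone}\ell(Y)\ge\epsilon\,r(Y)\quad\text{on }C.\end{equation}

\section{Final formula}\label{sec:final} In this section we turn cohomology classes into integrals and prove Theorem \ref{thm:main}.

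\subsection{Families of contours}
\begin{definition} A \emph{family of contours} is a co-oriented semialgebraic cycle $C'$ of codimension $s$ in $\widetilde\Omega=M^+\times Z^\circ$, such that $\ell\ge0$ on its support and the map $(m,\ell)$ is proper on its support. Its slice over $m$ is written $C'_m$.\end{definition}

\begin{proposition}\label{prop:contour} Let $\omega$ be nondegenerate on $D$, and let $C'$ be a family of contours. Let $\W\in\Wh_\omega(\pi)$ correspond to $[C']\otimes u$. Then, up to a fixed nonzero constant,
\[\W_v(m)=\int_{C'_m}\langle m^{-1}\phi_u,v\rangle\]
for all $v\in\tau$ and almost all $m\in M^+$. The integral converges absolutely.
\end{proposition}
\begin{proof} Semialgebraic sets have polynomial volume growth, so $C'$ defines a closed tempered current $\eta$. We extend the cocycle $\alpha=\phi_u\eta$ from $G^\circ$ to $G$.

Take $x=z_0$ in \eqref{eq:cocycle}. Then $\lambda(p)$ is a regular function of $g\in G_\C$ whose zero set is the complement of $N_\C Q$. Hence every regular function on $N_\C Q$ is bounded on $G^\circ$ by a constant times a power of $\|g\|(1+\delta)$. By properness and the \L{}ojasiewicz inequality \cite[\S2.6]{BCR}, $\delta$ is bounded on the support of $C'$ by a constant times a power of $\|m\|(1+\ell)$. Consequently
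\begin{equation}\label{eq:decay}\text{for every $j\geq0$, the function $e^{-\ell}\delta^j$ has moderate growth in $m$ on $C'$.}\end{equation}

So the integrals defining $\alpha$ converge absolutely against Schwartz functions on $G$, and they define an element $\tilde\alpha\in\mathcal C^s(G)$. Let $\beta\in C_c^\infty(\R)$ equal $1$ near $0$. By \eqref{eq:decay} and dominated convergence, $\beta(\delta/t)\alpha\to\tilde\alpha$ and $d\beta(\delta/t)\wedge\alpha\to0$ as $t\to\infty$. Thus $\tilde\alpha$ is a cocycle. By Theorem \ref{thm:top}, it represents $\W$.

Now apply \eqref{eq:penrose}. Restricting $\eta$ to $\fu\cap\k_\C$ picks out its $(0,s)$-component along $Z$, which is the only component that survives multiplication by $v$. So $\W_v$ is the direct image of $\langle\phi_u,v\rangle\wedge\eta$ under integration along $Z$. By the theorems of Sard and Fubini, this direct image is given at almost every $m$ by integration over the slice.
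\end{proof}

\subsection{The main theorem}
\begin{proof}[Proof of Theorem \ref{thm:main}] Lemma \ref{lem:generic}, Theorem \ref{thm:top} and Proposition \ref{prop:cell} give part (1). For positive $\omega$ they show that $u\mapsto[C]\otimes u$ is an isomorphism of $V$ onto $\Wh_\omega(\pi)$.

The inverse image of $C$ in $\widetilde\Omega$ is a family of contours. Indeed, suppose that $m$ and $\ell$ are bounded on a subset of it. Then $mY(z)$ is bounded by \eqref{eq:cone}, so $\delta(z)$ is bounded, and $z$ stays in a compact subset of $Z^\circ$ by Lemma \ref{lem:delta}(1). The slices of this family are the $\Gamma_m$. We have
\[(m^{-1}\phi_u)(z)=\chi_\omega(m\,n(z)m^{-1})\,n(z)m^{-1}u.\]
So Proposition \ref{prop:contour} gives \eqref{eq:main} almost everywhere on $M^+$, after rescaling the isomorphism. By $K_M$-equivariance the same holds on $M$.

For the last assertion, choose a connected neighborhood $\mathcal U$ of $1$ such that $|\ell(aY)-\ell(Y)|\le\frac\epsilon2r(Y)$ for $a\in\mathcal U$. For such $a$, the cycle $aC$ also gives a family of contours. It has the same class as $C$, and its slice over $m$ is $\Gamma_{a^{-1}m}$. By Fubini's theorem, for almost every $m_1$, formula \eqref{eq:main} holds with contour $\Gamma_{m_1}$ for almost every $m\in\mathcal Um_1$. Both sides are continuous in $m$, the right side by dominated convergence. So the formula holds on all of $\mathcal Um_1$.
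\end{proof}

\section{The two-step case}\label{sec:two} In this section we prove Theorem \ref{thm:two}. Thus $\g_j=0$ for $j>2$, $z_0=\exp(ie)x_0$, and $\theta=\exp(\frac\pi2\ad\zeta)$ with $\zeta=e-f$. In particular $\theta e=-f$ and $|e|=1$.

\subsection{The variety $Z^\circ$} The algebra $\fl$ is the centralizer of $\zeta$. On its orthogonal complement $\fl^\perp$ in $\k$, the operator $J=\frac14\ad\zeta$ is a complex structure. So $Z=K/L$ is a compact Hermitian symmetric space. Under the triple $(e,h,f)$, $\g$ is a sum of irreducible modules of dimensions $1$, $3$ and $5$, with $s$ summands of dimension $5$. The involution $\theta$ acts on their zero weight lines by $+1$, $-1$ and $+1$. It follows that
\[\g_1=[\k_M,e]\oplus\fc,\qquad\fc=[\m\cap\p,e],\qquad\dim[\k_M,e]=s,\]
and the sum is orthogonal. It also follows that
\begin{equation}\label{eq:isom}|[H,ke]|^2=2|H|^2\qquad(H\in\m\cap\p,\ k\in K_M).\end{equation}

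Let $\Y=K^0_{M,\C}\,e$. As the complexified orbit of a real vector under a compact group, $\Y$ is closed in $\g_{1,\C}$ and its real points are $K_M^0e$. The map $y\mapsto\exp(iy)x_0$ embeds $\Y$ as a closed $s$-dimensional subvariety of the irreducible variety $Z^\circ$. Hence $\Y\simeq Z^\circ$. Since $Z^\circ$ is $K_M$-stable, $K_Me=K_M^0e$, and so $Me$ is connected.

Let $\sigma$ be the automorphism equal to $(-1)^j$ on $\g_j$. It commutes with $\theta$ and anticommutes with $J$. So $\fl^\perp=\fs\oplus J\fs$, where $\fs=(\fl^\perp)^\sigma$. The map $\iota(y)=y+\theta y$ is a $K_M$-equivariant similarity of $\g_1$ onto $\k^{-\sigma}$, and $\iota(e)=\zeta$. The orbit of $\zeta$ under the connected complex group with Lie algebra $\k_\C^\sigma$ has dimension $s$ and contains the closed set $\iota(\Y)$, so it equals $\iota(\Y)$. We may therefore define
\begin{equation}\label{eq:Gamma0}\Gamma_0=\iota^{-1}\{\exp(i\ad A)\zeta:A\in\fs\}\subseteq\Y.\end{equation}
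This is a semialgebraic cell, stable under the centralizer of $e$ in $K_M$.

\subsection{The maximum}
\begin{lemma}\label{lem:max} For $y\in Me$, the function $(y,\cdot)$ on $K_Me$ attains its maximum at a single point. The maximum is positive and nondegenerate.\end{lemma}
\begin{proof} For $y=[H,e]\in\fc$ with $H\in\m\cap\p$, put $y^2=[H,y]$. Differentiating \eqref{eq:isom} in $k$ shows that $y^2$ is orthogonal to $[\k_M,e]$, so $y^2\in\fc$. Consider the flow $\dot y=-y^2$ on $\fc$, and put $a=(y,e)$. By \eqref{eq:isom},
\[\dot a=-|y|^2,\qquad\tfrac d{dt}(y,ke)=-(y,[H,ke])\ge-|y|^2.\]
So $(y,e-ke)$ is nonincreasing along the flow, for every $k\in K_M$.

While $a>0$, the point $\hat y=y/a$ follows, after a change of time, the vector field $-\hat y^2+|\hat y|^2\hat y$ on the hyperplane $\{a=1\}$. This field vanishes at $e$, with linearization $-1$. Let $\mathcal B$ be the basin of attraction of $e$; it is open in the hyperplane.

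If $\hat y=e+\eta$ with $\eta$ small, then $(\hat y,e-ke)\geq\frac14|e-ke|^2$, because $\eta$ is normal at $e$ to the compact manifold $K_Me$. By monotonicity, each $y\in\mathcal B$ satisfies $(y,e-ke)\ge c_y|e-ke|^2$ for some $c_y>0$. So the conclusion of the lemma holds on $\mathcal R=\R_{>0}K_M\mathcal B$.

It remains to show that $\mathcal R$ is open and relatively closed in $\g_1\cap\{\delta>0\}$. Then it contains the connected set $Me$.

Nondegeneracy of the maximum says that $([A,y],[A,e])>0$ for $y\in\mathcal B$ and $A\in\k_M$ with $[A,e]\ne0$. Hence $\fc+[\k_M,y]=\g_1$, and $\mathcal R$ is open.

Next, $|\dot y|\le c_1|y|^2=-c_1\dot a$ for a constant $c_1$. Integrating until $\hat y$ is close to $e$ shows that $\mathcal B$ is bounded. So $\overline{\mathcal B}$ is compact and invariant. Lemma \ref{lem:delta}(2) gives $\frac d{dt}\log\delta(y)=-B(h,H)=-a$, and therefore
\[\tfrac d{dt}\log\delta(\hat y)=(|y|^2-a^2)/a.\]
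This is positive unless $\hat y=e$. Thus a trajectory in $\overline{\mathcal B}$ that starts with $\delta>0$ converges to $e$, and $\overline{\mathcal B}\cap\{\delta>0\}=\mathcal B$. As $K_M$ and $\overline{\mathcal B}$ are compact, $\mathcal R$ is closed in $\{\delta>0\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}] Let $\mathcal N$ be the normal bundle of $Z$ in $X$. The $K$-types of $\pi^j$ occur in the groups $H^{s-j}(Z,Sym^r\mathcal N\otimes\V^\vee\otimes\kappa_Z)$ for $r\geq0$; see \cite[Theorem 5.35]{KV}. On the fiber of each of these bundles $\zeta$ acts by a scalar, so each is a direct sum of irreducible bundles. If $\tau\ne0$, each is globally generated. Bott's theorem now gives \eqref{eq:van}.

For generic $\omega$ and $x=\exp(ie_\omega)x_0$, the element $-i(e_\omega-\omega)$ defines the grading attached to the pair $(\q_x,\q_{\bar x})$. So if $\omega$ is positive, $e_\omega-\omega$ is $G$-conjugate to $\zeta$. A real $\mathfrak{sl}_2$-triple is determined up to $G$-conjugacy by the class of this difference \cite[Chapter 9]{CM}. Hence the positive elements form the orbit $Mf$.

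Fix a positive $\omega$ and $m\in M^+$. Then $B(\omega,m\,\cdot)=(y_m,\cdot)$ with $y_m=-\theta(m^{-1}\omega)\in Me$, and Lemma \ref{lem:max} gives $k_m$. Put $y=k_m^{-1}y_m\in\fc$. The element $\iota y$ is orthogonal to $\fs$ and to $J\fs=[\k_M,\zeta]$, so it lies in $\fl$. The quadratic form
\[q(A)=-(\iota y,(\ad A)^2\zeta)\]
on $\fl^\perp$ is therefore invariant under $J$ and under $\sigma$. It is positive definite on $\fs$ by Lemma \ref{lem:max}, hence on all of $\fl^\perp$.

By the theory of strongly orthogonal roots, any $A\in\fl^\perp$ can be written $\sum t_jA_j$. Here the $A_j\in\fl^\perp$ lie in commuting $\ad\zeta$-stable copies of $\mathfrak{su}_2$, and $(\ad A_j)^3\zeta=-[A_j,\zeta]$. Since $[A_j,\zeta]$ is orthogonal to $\fl$,
\[(\iota y,\exp(i\ad A)\zeta)=(\iota y,\zeta)+\sum_j(\cosh t_j-1)\,q(A_j)\ \ge\ (\iota y,\zeta)+\tfrac12q(A).\]
So $(y,\cdot)$ is real, positive and proper on $\Gamma_0$, locally uniformly in $m$. It has a unique minimum, at $e$, and this minimum is nondegenerate.

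The point $k_me$ is a Nash function of $m$. So the cells $k_m\Gamma_0$ form a family of contours $C'$, and $[C']=c_2[C]$ for an integer $c_2$ that does not depend on $V$. Proposition \ref{prop:contour} shows that the integral in the theorem equals $c_2\W_v^{\omega,u}(m)$ for almost all $m$, and then for all $m$ by continuity. To see that $c_2\neq0$, choose $V$, $u$ and $v$ so that the integrand is nonzero at $k_1e$. Laplace's method shows that the integral is nonzero at $m=d_t$ for large $t$.
\end{proof}

\subsection{Examples}\label{subsec:ex} In these examples $\V=\mathcal O_X(-k)$. For $m\in M^+$ we then have $m^{-1}u=\nu(m)^ku$, where $\nu$ is the fundamental character. All formulas hold up to a nonzero constant.

\subsubsection{The quaternionic groups} Take $P$ to be the Heisenberg parabolic and $k=n+1$. Then $\Y=\{te_++t^{-1}e_-:t\in\C^\times\}$, where $e_\pm$ are multiples of the vectors $r_0(\pm i)$ of \cite{Pol}. With suitable normalizations, $B(\omega,my)=\frac12(tp+t^{-1}\bar p)$, where $p=p(m)$ is as in \eqref{eq:Pol}. The forms $\langle\exp(iy)u,v\rangle$ are spanned by $t^j\,dt/t$ with $|j|\le n$. The contour is the ray $tp>0$, and
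\[\nu(m)^{n+1}\int_{tp>0}e^{-(tp+t^{-1}\bar p)/2}\,t^j\,\frac{dt}t=2\nu(m)^{n+1}(|p|/p)^jK_j(|p|).\]

The same computation applies to any non-generic $\omega$ for which $p$ has no zero. The two points of $Z\setminus Z^\circ$ are fixed by $e_+$ and $e_-$ respectively, so such an $\omega$ is nondegenerate on $D$. In $\widetilde\Omega=M^+\times\C^\times$, the set $\{\ell<0\}=\{\re(tp)<0\}$ is contractible. Hence $H^1(\Omega,\Omega_-;\Z)$ is infinite cyclic and generated by the family of rays. Theorem \ref{thm:top} and Proposition \ref{prop:contour} then give \eqref{eq:Pol}.

\subsubsection{Split $E_7$} Take the orbit $A_2+3A_1$, for which $\dim\g_1=35$ and $\dim\g_2=7$. Then $(\k,\k^\sigma)=(\mathfrak{su}_8,\mathfrak{so}_8)$, $Z=\mathbf P^7$, and $\Y=\{a\in\C^8:a^ta=1\}/\pm1$. On $\Y$ we have $B(\omega,my)=a^tTa$, where $T$ is a real symmetric traceless matrix that depends linearly on $m^{-1}\omega$. By Lemma \ref{lem:max}, its eigenvalues satisfy $\sigma_1>\sigma_2\ge\cdots\geq\sigma_8$. If $a_1$ is a unit eigenvector for $\sigma_1$, the contour is the hyperbolic space
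\[\mathcal H(a_1)=\big\{(1+|w|^2)^{1/2}a_1+iw:\ w\in\R^8,\ w\perp a_1\big\}.\]

Lines in $Z$ have degree $2$ in $X$. So $\tau$ is the space of homogeneous polynomials of degree $2k-8$, and we need $k\ge4$; for $k\geq14$, $\pi$ is a discrete series representation. Since $K_M^0$ is semisimple and $K^0_{M,\C}$ is transitive on $\Y$, Theorem \ref{thm:two} reads
\[\W_v(m)=\nu(m)^k\int_{\mathcal H(a_1)}e^{-a^tTa}\,v(a)\,da,\]
with $da$ the invariant measure.

Take $v(a)=(x^ta)^{2k-8}$. For $\sigma_2<\re z<\sigma_1$, the integral of $e^{-a^t(T-z)a}v(a)$ over $\R a_1\oplus ia_1^\perp$ is Gaussian. Evaluating it and inverting the Laplace transform at $a^ta=1$ gives
\[\W_v(m)=\nu(m)^k\int_{\gamma-i\infty}^{\gamma+i\infty}e^{-z}\,\frac{\big(x^t(T-z)^{-1}x\big)^{k-4}}{\sqrt{-\det(T-z)}}\,dz,\qquad\sigma_2<\gamma<\sigma_1,\]
with the square root positive at $z=\gamma$.

\subsubsection{Split $E_8$} Take the orbit $2A_2$, for which $\dim\g_1=64$ and $\dim\g_2=14$. Then $(\k,\k^\sigma)=(\mathfrak{so}_{16},\mathfrak{so}_8\oplus\mathfrak{so}_8)$ and $Z$ is a quadric in $\mathbf P^{15}$. The set $Z^\circ$ consists of the points $[a,ib]$ with $a^ta=b^tb=1$. Now $B(\omega,my)=a^tTb$ for a real $8\times8$ matrix $T$. Its largest singular value is simple, with unit singular vectors $a_1$ and $b_1$. For $k\geq7$ and $v$ homogeneous of degree $2k-14$,
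\[\W_v(m)=\nu(m)^k\int_{\mathcal H(a_1)\times\mathcal H(b_1)}e^{-a^tTb}\,v(a,ib)\,da\,db.\]
For $k\ge23$, $\pi$ is a discrete series representation.

\section{Cusp forms}\label{sec:cusp} We return to the general case, with $G$ and $h$ defined over $\Q$, and prove Corollary \ref{cor:FE}. The argument is modeled on the deformation of Whittaker pairs in \cite{GoGoSa} and on the optimal points of Moy and Prasad \cite{MP}.

\subsection{Non-generic coefficients} Let $\varphi$ be a cuspidal modular form of weight $V$. Let $\fa\ni h$ be the real Lie algebra of a maximal $\Q$-split torus. For $H\in\fa$, let $U_H^>\subseteq U_H^\ge$ be the unipotent $\Q$-groups whose Lie algebras are the sums of the eigenspaces of $\ad H$ with eigenvalue $>2$ and $\ge2$. A rational $f$ with $[H,f]=-2f$ defines an automorphic character of $U_H^\ge/U_H^>$. Say that $(H,f)$ \emph{occurs} if the corresponding Fourier coefficient of some $\varphi_v$ is not identically zero on $G(\A)$.

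By the graded Jacobson--Morozov theorem, $f$ belongs to a rational triple $(e',h',f)$ that commutes with $H-h'$. (Take $e'=h'=0$ if $f=0$.) After conjugating by a rational element that centralizes $H$, we may assume that $h'\in\fa$.

\begin{lemma}\label{lem:norm} If $(H,f)$ occurs, then $|h'|\le|h|$.\end{lemma}
\begin{proof} We first show, as in \cite{Mat}, that $f$ lies in the associated variety of the annihilator of $\pi$. Evaluating the Fourier coefficient at a suitable point of $G(\A_f)$ gives a nonzero functional $\Lambda$ on $\pi$. It satisfies $\Lambda(Av)=2\pi iB(f,A)\Lambda(v)$ for $A\in\mathrm{Lie}\,U_H^\ge$.

Let $R\in U(\g_\C)$ annihilate $\pi$ and have degree $d$ and symbol $p$. Its component of $H$-weight $2d$ also annihilates $\pi$. Write this component in a PBW basis of eigenvectors, in order of decreasing weight. Each monomial either begins with a factor of weight $>2$ or consists of $d$ factors of weight $2$. Applying $\Lambda$ gives $p(f)=0$.

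The annihilator of $\pi$ contains that of the generalized Verma module from which $\pi$ is built. The associated variety of the latter ideal is $G_\C\n^-_\C$ \cite{BB}. So $f\in G_\C\n_\C^-$.

Conjugate the triple in $G_\C$ so that $e'=-\theta\bar f$. Then conjugate it by the compact form of $G_\C$ so that $f=\sum_{j\ge1}f_{-j}$ with $f_{-j}\in\g_{-j,\C}$. In the Hermitian norm $\|A\|^2=-B(A,\theta\bar A)$ we obtain
\[B(h,h')=B([f,h],e')=\sum_j2j\|f_{-j}\|^2\ge2\|f\|^2=B(h',h').\]
The Cauchy--Schwarz inequality now gives the lemma.
\end{proof}

\begin{proposition}\label{prop:cusp} If $(h,\omega)$ occurs, then $\omega$ is generic.\end{proposition}
\begin{proof} Let $\mathcal A\subseteq\fa$ be the set of $H$ for which some $\varphi_v$ has a nonzero constant term along $U_H^>$. Equivalently, $H\in\mathcal A$ if some pair $(H,f)$ occurs. The set $\mathcal A$ is closed, because $U_{H'}^>\supseteq U_H^>$ for $H'$ near $H$. It is bounded, because for large $H$ the group $U_H^>$ contains the unipotent radical of a maximal $\Q$-parabolic, and $\varphi$ is cuspidal. It contains $h$.

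Let $H\in\mathcal A$ have maximal norm, let $(H,f)$ occur, and put $H_1=H-h'$. For small $t>0$ we have
\[U_H^>\subseteq U_{H+tH_1}^>\subseteq U_H^\ge.\]
The character defined by $f$ is trivial on the middle group, because $[H_1,f]=0$. So $H+tH_1\in\mathcal A$. But $H_1$ is orthogonal to $h'=[e',f]$, and hence
\[|H+tH_1|^2=|H|^2+(2t+t^2)|H_1|^2.\]
Maximality forces $H_1=0$, that is, $H=h'$.

Lemma \ref{lem:norm} now gives $|H|\le|h|$. So $h$ itself has maximal norm in $\mathcal A$, and the previous paragraph applies to $(h,\omega)$. It shows that $h$ is the neutral element of a triple containing $\omega$, so $\omega$ is generic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:FE}] Expand $\varphi_v^0$ in a Fourier series along $N/[N,N]$. On $G(\R)$, the term indexed by $\omega\in2\pi\g_{-1}(\Q)$ is an element of $\Wh_\omega(\pi)$. It vanishes for non-generic $\omega$ by Proposition \ref{prop:cusp}. For generic $\omega$ it is given by Theorem \ref{thm:main}.\end{proof}

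\end{document}
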